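\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,cite}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\NB}{\overline{\mathbf{N}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ct}{C_{tem}^+}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Clustering for SHE with sublinear coefficients]{Long-time clustering for stochastic heat equation with sublinear coefficients}
\author{Claude}
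\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the stochastic heat equation $\partial_tu=\frac12\partial_x^2u+u^\gamma\xi$ for every $\gamma\in(0,1)$. The solution breaks up into rare clusters. These are governed by a self-similar measure which plays the role of the canonical measure of super-Brownian motion, although there is no branching property when $\gamma\neq\frac12$. We obtain the exact asymptotics of the survival probability, which has order $t^{-\kappa}$ with $\kappa=\frac{3-2\gamma}{4-4\gamma}$, a Yaglom theorem, the exact asymptotics of all moments, and local extinction in finite time. The integral of the flat solution over $[0,N]$ is asymptotically Gaussian if $N\gg t^\kappa$, compound Poisson if $N\sim rt^\kappa$, and $o(N)$ if $N\ll t^\kappa$. The same cluster measure governs every positive Lipschitz coefficient that vanishes linearly at zero and is asymptotic to $u^\gamma$ at infinity.
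\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of the equation
\begin{align}\label{eq:SHE}
\begin{cases}
\partial_tu(t,x)=\frac12\partial_x^2u(t,x)+\sigma(u(t,x))\xi(t,x),\quad t>0,\ x\in\R,\\
u(0)=u_0\ge0,
\end{cases}
\end{align}
driven by space-time white noise $\xi$. With $p_t$ the heat kernel and $P_tf=p_t*f$, its meaning in the sense of Walsh \cite{Wal86} is
\begin{align*}
u(t,x)=P_tu_0(x)+\int_{[0,t]\times\R}p_{t-s}(x-y)\sigma(u(s,y))\,\xi(\d s\,\d y).
\end{align*}
Fix $\gamma\in(0,1)$. We treat two kinds of coefficients.
\begin{itemize}
\item[(A)] $\sigma(z)=z^\gamma$.
\item[(B)] $\sigma$ is Lipschitz, $\sigma(0)=0$, $\sigma(z)\ge c\min(z,z^\gamma)$ for some $c>0$, and $\sigma(z)/z^\gamma\to1$ as $z\to\infty$. An example is $z(1+z)^{\gamma-1}$.
\end{itemize}
We call $u_0$ \emph{localized} if it is continuous, compactly supported and not identically zero, and \emph{flat} if $u_0\equiv1$.

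In case (B) the solution is unique. In case (A), \emph{the solution} means the limit in law, as $n\to\infty$, of the solutions with the Lipschitz coefficients
\begin{align*}
\rho_n(z)=\min(nz,z^\gamma).
\end{align*}
The limit exists by Section \ref{sec:concave}. Apart from a cutoff at infinity, this is the approximation used by Mueller and Pu \cite{MuP25}. Its limit is the only nonnegative solution in law if $\gamma=\frac12$ \cite{Per02}, if $\gamma\ge\frac34$ \cite{MP11,LXY26a}, or if $\gamma>\frac12$ and $u_0$ is localized \cite{Myt98}. We use no uniqueness theorem in case (A). Pathwise uniqueness can in fact fail when $\gamma=\frac12$ \cite{LS26}.

For flat data and \emph{fixed} $t$, the spatial integral
\begin{align*}
S_{N,t}=\int_0^Nu(t,x)\,\d x
\end{align*}
satisfies a central limit theorem as $N\to\infty$. This is due to Huang, Nualart and Viitasaari \cite{HNV20} for Lipschitz coefficients, and to Mueller and Pu \cite{MuP25} in case (A). For $\sigma(z)=\sqrt z$ the solution is the density of super-Brownian motion, and the picture at \emph{large} times is also known, and is far from Gaussian. The process dies out locally and its mass collects in distant clumps, which are described by the canonical measure; see \cite{Daw77,DF88,Isc88} and \cite[Section II.7]{Per02}. That theory rests on the branching property.

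Much less is known for other exponents. The compact support property was proved in \cite{MP92,Shi94,Kry97}. Chen and Xia \cite{CX23} proved upper bounds on moments, which in case (A) give $\E[u(t,0)^k]\lesssim t^{k/(4-4\gamma)}$ for $t\ge1$. Two-sided moment bounds for $\gamma=\frac12$ are in \cite{HWXZ24}. Kim and Yi \cite{KY22} studied $S_{N,t}$ with $N$ growing exponentially in $t$, for Lipschitz coefficients. To our knowledge, neither the survival probability nor a scaling limit had been determined for any $\gamma\ne\frac12$.

We do this for all $\gamma\in(0,1)$. Put
\begin{align*}
\theta=\frac1{4(1-\gamma)},\qquad \kappa=\theta+\frac12,\qquad
u_\lambda(t,x)=\lambda^{-\theta}u(\lambda t,\lambda^{1/2}x).
\end{align*}
At time $t$, a cluster will have height $t^\theta$, width $t^{1/2}$ and mass $t^\kappa$. Let $\HH=(0,\infty)\times\R$, and let $\CC$ be the space of continuous functions $w:\HH\to\R_+$ with the topology of locally uniform convergence. For a measure $\NN$ on $\CC$, let $\NN_x$ be its image under $w\mapsto w(\cdot,\cdot-x)$, and let $\NB=\int_\R\NN_x\,\d x$. The total mass of a measure, or of a nonnegative function on $\R$, is written $\|\cdot\|$.

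\begin{theorem}\label{th:cluster}
There is a sigma-finite measure $\NN$ on $\CC\setminus\{0\}$, depending only on $\gamma$, such that the following assertions hold in both cases \textup{(A)} and \textup{(B)}.
\begin{enumerate}
\item Let $F:\CC\to\R$ be bounded, continuous, and zero in a neighborhood of $0$. As $\lambda\to\infty$,
\begin{align*}
\lambda^\kappa\,\E[F(u_\lambda)]&\to\|u_0\|\,\NN[F]&&\text{if $u_0$ is localized},\\
\lambda^\theta\,\E[F(u_\lambda)]&\to\NB[F]&&\text{if $u_0$ is flat}.
\end{align*}
\item $\NN[w(t,x)]=p_t(x)$ on $\HH$, and the image of $\NN$ under $w\mapsto w_\lambda$ is $\lambda^{-\kappa}\NN$.
\item If $u_0$ is flat and $p\ge1$, then
\begin{align}\label{eq:moments}
\lim_{t\to\infty}t^{-(p-1)\theta}\,\E[u(t,0)^p]=\NB[w(1,0)^p]\in(0,\infty).
\end{align}
\end{enumerate}
\end{theorem}

Thus the H\"older equation describes the large scales of a whole class of Lipschitz equations, and only the behavior of $\sigma$ at infinity is retained. In case (A) the solution can vanish, and we obtain analogues of the theorems of Kolmogorov and Yaglom. Define
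\begin{gather*}
c_1=\NN\{w(1,\cdot)\not\equiv0\},\qquad c_2=\NN\{w\not\equiv0\text{ on }(0,\infty)\times(1,\infty)\},\\
c_3=\NB\{w(1,0)>0\}.
\end{gather*}

\begin{theorem}\label{th:ext}
The constants $c_1,c_2,c_3$ are positive and finite, and $\NN$-a.e.\ $w$ has bounded support. In case \textup{(A)} the following assertions hold.
\begin{enumerate}
\item If $u_0$ is localized, then as $t,R\to\infty$,
\begin{align*}
\P\{u(t,\cdot)\not\equiv0\}&\sim c_1\|u_0\|\,t^{-\kappa},\\
\P\{u\not\equiv0\text{ on }(0,\infty)\times(R,\infty)\}&\sim c_2\|u_0\|\,R^{-2\kappa}.
\end{align*}
As $\lambda\to\infty$, the law of $u_\lambda$ given $u(\lambda,\cdot)\not\equiv0$ converges weakly on $\CC$ to $\NN(\,\cdot\mid w(1,\cdot)\not\equiv0)$.
\item If $u_0$ is flat, then $\P\{u(t,0)>0\}\sim c_3t^{-\theta}$, and \eqref{eq:moments} holds for all $p>0$. For each $\beta<\kappa$, almost surely $u(t,\cdot)$ vanishes on $[-t^\beta,t^\beta]$ for all large $t$.
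\end{enumerate}
\end{theorem}

The last theorem shows exactly how long the central limit theorem of \cite{HNV20,MuP25} remains valid, and what replaces it afterwards.

\begin{theorem}\label{th:avg}
Let $u_0$ be flat, in case \textup{(A)} or \textup{(B)}. Let $t\to\infty$ and $N=N(t)>0$.
\begin{enumerate}
\item If $N/t^\kappa\to\infty$, then
\begin{align*}
\frac{S_{N,t}-N}{\sqrt{Nt^\kappa}}\xrightarrow{\rm d}{\rm N}(0,v),\qquad v=\NN\big[\|w(1,\cdot)\|^2\big]\in(0,\infty).
\end{align*}
\item If $N/t^\kappa\to r\in(0,\infty)$, and $\{w_i\}$ is a Poisson process with intensity $r\NN$, then
\begin{align*}
t^{-\kappa}S_{N,t}\xrightarrow{\rm d}\sum_i\|w_i(1,\cdot)\|,\qquad
t^{-\theta}\max_{0\le x\le N}u(t,x)\xrightarrow{\rm d}\sup_{i,x}w_i(1,x).
\end{align*}
In case \textup{(A)}, moreover, $\P\{S_{N,t}=0\}\to\e^{-c_1r}$.
\item If $N/t^\kappa\to0$, then $S_{N,t}/N\to0$ in probability.
\end{enumerate}
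\end{theorem}

When $\gamma=\frac12$, $\NN$ is the canonical measure of super-Brownian motion, $c_1=2$ and $v=1$. We have no closed form for the constants otherwise. Our proofs do not cover bounded coefficients ($\gamma=0$).

The main tool is concavity in the initial condition. Cox, Fleischmann and Greven \cite{CFG96} showed that interacting diffusions preserve the cone of functions with nonnegative second derivatives, and used this to compare noise coefficients. Their comparison was carried over to the stochastic heat equation in \cite{JKM17,CK20}. Our main observation, Proposition \ref{prop:linear}, is that the same property forces the Laplace functional to be asymptotically \emph{linear} in small initial conditions, whatever their shape. This replaces the branching property, and the slope at zero is the Laplace exponent of $\NN$.

Section \ref{sec:mass} shows that the mass at time $t$ is carried by solutions of total mass of order $t^\kappa$. We prove Theorem \ref{th:cluster} in Section \ref{sec:cluster} and Theorem \ref{th:ext} in Section \ref{sec:ext}. Section \ref{sec:avg} deduces Theorem \ref{th:avg} by means of associativity, following the approach of \cite{MuP25}.

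We end with some notation. $\Ct$ is the set of nonnegative continuous functions on $\R$ that are $O(\e^{\delta|x|})$ for every $\delta>0$, and $C_c^+$ denotes nonnegative continuous functions of compact support. The bracket $\la\cdot,\cdot\ra$ is the integral of a function against a measure or another function. The positive constants $c,C$ may differ at each appearance.

\section{Concavity}\label{sec:concave}

Let $\mathscr L$ be the set of Lipschitz functions $\rho:\R_+\to\R_+$ with $\rho(0)=0$. For $\rho\in\mathscr L$ and $f\in\Ct$, equation \eqref{eq:SHE} with coefficient $\rho$ and initial condition $f$ has a unique solution $u\in C(\R_+,\Ct)$. It is Markov, is nondecreasing in $f$, and has mean $P_tf$; see \cite{Shi94}.

Let $\Phi$ be the set of finite measures with compact support in $\HH$. It contains $C_c^+(\HH)$. For $\varphi\in\Phi$ put
\begin{align*}
\Psi_\rho(f,\varphi)=\E\big[1-\e^{-\la u,\varphi\ra}\big],\qquad
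G\varphi(x)=\int p_t(x-y)\,\varphi(\d t\,\d y).
\end{align*}
We omit $\varphi$ when it is fixed. Let $t_\varphi$ be the smallest time in the support of $\varphi$. For $s<t_\varphi$, let $\varphi^s$ be $\varphi$ translated by $-s$ in time, so that $G\varphi=P_sG\varphi^s$.

The next lemma is the continuum form of the cone property in \cite{CFG96}. Its first assertion is contained in \cite[Theorem 1.5]{CK20}. A proof is recalled in the Appendix.

\begin{lemma}\label{lem:CFG}
Let $\rho,\rho'\in\mathscr L$ and $f,g,h\in\Ct$. If $\rho\le\rho'$, then $\Psi_\rho(f)\ge\Psi_{\rho'}(f)$. Moreover,
\begin{align}\label{eq:concave}
0\le\Psi_\rho(f+g+h)-\Psi_\rho(f+h)\le\Psi_\rho(f+g)-\Psi_\rho(f).
\end{align}
\end{lemma}

In particular, $\Psi_\rho$ is nondecreasing and subadditive in $f$, and $s\mapsto\Psi_\rho(f+sg)$ is concave on $\R_+$. Since $\Psi_\rho(g,\varphi)\le\la g,G\varphi\ra$, we also have
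\begin{align}\label{eq:lip}
|\Psi_\rho(f,\varphi)-\Psi_\rho(g,\varphi')|\le\la|f-g|,G\varphi\ra+\la g,G|\varphi-\varphi'|\ra.
\end{align}

Consider the solutions with coefficients $\rho_n$ and a fixed initial condition $f\in\Ct$. Their laws are tight in $C(\R_+,\Ct)$, and every limit point as $n\to\infty$ is a weak solution in case (A), with mean $P_tf$; see \cite{Shi94} and the proof of \cite[Theorem 1.1]{MP11}. By Lemma \ref{lem:CFG}, $\Psi_{\rho_n}$ decreases to a limit $\Psi$, so there is only one limit point. This defines the solution in case (A), and we set $\Psi_\rho=\Psi$ for $\rho(z)=z^\gamma$.

The functional $\Psi$ inherits \eqref{eq:concave} and \eqref{eq:lip}. By \eqref{eq:lip}, $\Psi_{\rho_n}\to\Psi$ uniformly on compact subsets of $\Ct$. Hence the Markov property
\begin{align}\label{eq:Markov}
\E\big[1-\e^{-\la u,\varphi\ra}\mid u(s,\cdot)\big]=\Psi_\rho(u(s,\cdot),\varphi^s),\qquad s<t_\varphi,
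\end{align}
holds for $\rho(z)=z^\gamma$ as well.

Since $\theta(1-\gamma)=\frac14$, the field $u_\lambda$ solves \eqref{eq:SHE} with coefficient and initial condition
\begin{align*}
\sigma_\lambda(z)=\lambda^{-\gamma\theta}\sigma(\lambda^\theta z),\qquad f_\lambda(x)=\lambda^{-\theta}u_0(\lambda^{1/2}x).
\end{align*}
This operation maps $\rho_n$ to $\rho_{n\lambda^{1/4}}$. So in case (A), $u_\lambda$ is the solution started from $f_\lambda$.

Fix $A\ge1$ with $\sigma(z)\le Az^\gamma$. Let $\mathscr S$ consist of $z^\gamma$ and all $\rho\in\mathscr L$ with $\rho(z)\le Az^\gamma$. It contains every $\sigma_\lambda$ and every $\rho_n$. Uniform estimates over $\mathscr S$ will be proved for Lipschitz $\rho$; they pass to $z^\gamma$ in the limit. Let $\mathcal M_R$ be the set of measures on $\R$ of mass at most $R$. It is compact in the vague topology.

\begin{lemma}\label{lem:equi}
For $\varphi\in\Phi$ and $R>0$, the functions $\Psi_\rho(\cdot,\varphi)$, $\rho\in\mathscr S$, extend to an equicontinuous family on $\mathcal M_R$.
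\end{lemma}

\begin{proof}
Let $f\in C_c^+(\R)$, $0<s<t_\varphi$ and $g=f+s^\theta$. For $0<r<t$, we have
\begin{align*}
\|p_{t-r}(x-\cdot)p_r(\cdot-z)\|_{L^2}=p_t(x-z)\,(4\pi r(t-r)/t)^{-1/4}.
\end{align*}
By Minkowski's inequality,
\begin{align*}
\int_0^t\!\!\int_\R p_{t-r}(x-y)^2(P_rg(y))^2\,\d y\,\d r\le C\sqrt t\,(P_tg(x))^2.
\end{align*}
Let $K$ be the supremum of $\|u(t,x)\|_{L^2(\Omega)}/P_tg(x)$ over $t\le s$ and $x\in\R$. It is finite for Lipschitz $\rho$. It\^o's isometry and H\"older's inequality give, for $t\le s$,
\begin{align*}
\|u(t,x)-P_tf(x)\|_{L^2(\Omega)}\le CK^\gamma s^{1/4}(P_tg(x))^\gamma.
\end{align*}
Since $P_tg\ge s^\theta$, it follows that $K\le1+CK^\gamma$, so $K\le C$. By \eqref{eq:Markov}, \eqref{eq:lip} and H\"older's inequality,
\begin{align}\label{eq:smooth}
|\Psi_\rho(f,\varphi)-\Psi_\rho(P_sf,\varphi^s)|\le Cs^{1/4}\|\varphi\|^{1-\gamma}\big(\la f,G\varphi\ra+s^\theta\|\varphi\|\big)^\gamma.
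\end{align}

Vague convergence in $\mathcal M_R$ implies bounded pointwise convergence of $P_s\mu$. So for fixed $s$, the functions $\mu\mapsto\Psi_\rho(P_s\mu,\varphi^s)$ are equicontinuous by \eqref{eq:lip}. By \eqref{eq:smooth}, as $s\to0$ they approximate $\Psi_\rho(\cdot,\varphi)$, uniformly in $\rho$, on the dense set $C_c^+(\R)\cap\mathcal M_R$. The lemma follows.
\end{proof}

By approximation, the extension agrees with the original definition on integrable $f\in\Ct$, and \eqref{eq:concave} and \eqref{eq:lip} hold for finite measures. By concavity we may define
\begin{align*}
V\varphi(x)=\lim_{\eta\downarrow0}\frac{\Psi(\eta\delta_x,\varphi)}\eta=\sup_{\eta>0}\frac{\Psi(\eta\delta_x,\varphi)}\eta.
\end{align*}

\begin{proposition}\label{prop:linear}
If $\rho\in\mathscr S$ and $\mu$ is a measure with $\|\mu\|\le\eta$, then
\begin{align}\label{eq:lower}
\Psi_\rho(\mu,\varphi)\ge\frac1{\eta+\|\mu\|}\int_\R\Psi_\rho(\eta\delta_x,\varphi)\,\mu(\d x).
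\end{align}
If $\mu$ is a finite measure or belongs to $\Ct$, then
\begin{align}\label{eq:upper}
\Psi(\mu,\varphi)\le\la\mu,V\varphi\ra.
\end{align}
\end{proposition}

\begin{proof}
Suppose first that $\mu=\sum_{j\le n}m_j\delta_{x_j}$, with partial sums $\mu_j$. Since $m_j\le\eta$, concavity and monotonicity give
\begin{align*}
\Psi_\rho(\mu_j)-\Psi_\rho(\mu_{j-1})
&\ge\frac{m_j}\eta\big[\Psi_\rho(\mu_{j-1}+\eta\delta_{x_j})-\Psi_\rho(\mu_{j-1})\big]\\
&\ge\frac{m_j}\eta\big[\Psi_\rho(\eta\delta_{x_j})-\Psi_\rho(\mu)\big].
\end{align*}
Summing over $j$ gives \eqref{eq:lower}. Subadditivity gives $\Psi(\mu)\le\sum_j\Psi(m_j\delta_{x_j})$, and hence \eqref{eq:upper}.

For a general finite $\mu$, apply these inequalities to $\frac{\|\mu\|}n\sum_{j\le n}\delta_{X_j}$, where the $X_j$ are independent with law $\mu/\|\mu\|$. Take expectations and let $n\to\infty$, using Lemma \ref{lem:equi}. For $\mu\in\Ct$, truncate and use \eqref{eq:lip}.
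\end{proof}

The operator $V$ commutes with spatial translations and satisfies
\begin{align}\label{eq:V}
V\varphi\le G\varphi,\qquad|V\varphi-V\varphi'|\le G|\varphi-\varphi'|,\qquad V\varphi\le P_sV\varphi^s.
\end{align}
The first two bounds come from \eqref{eq:lip}. For the third, \eqref{eq:Markov} and \eqref{eq:upper} give $\Psi(f,\varphi)\le\la f,P_sV\varphi^s\ra$, and we let $f\to\eta\delta_x$.

The last lemma of this section is an invariance principle. A comparison of Laplace transforms combined with rescaling is also used in \cite{LXY26b}, to prove uniqueness in law for density-dependent branching.

\begin{lemma}\label{lem:inv}
For $\varphi\in\Phi$ and $R>0$, $\Psi_{\sigma_\lambda}(\cdot,\varphi)\to\Psi(\cdot,\varphi)$ uniformly on $\mathcal M_R$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Only case (B) needs a proof. By Lemma \ref{lem:equi}, it suffices to prove convergence at each $f\in C_c^+(\R)$. For $a>0$ let $b=a^{1/(1-\gamma)}$. Dividing the solution by $b$ shows that
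\begin{align}\label{eq:amp}
\Psi_{a\rho_n}(f,\varphi)=\Psi_{\rho_{an}}(f/b,b\varphi)\to\Psi(f/b,b\varphi)\quad\text{as }n\to\infty.
\end{align}

If $a<1$, then $\sigma\ge a\rho_n$ for some $n>0$. Hence $\sigma_\lambda\ge a\rho_{n\lambda^{1/4}}$, and Lemma \ref{lem:CFG} gives $\limsup\Psi_{\sigma_\lambda}(f,\varphi)\le\Psi(f/b,b\varphi)$.

If $a>1$, then $\sigma((z-K)^+)\le a\rho_1(z)$ for all $z$, for some $K\ge1$. Put $\eta=K\lambda^{-\theta}$. If $U$ solves the equation with coefficient $\sigma_\lambda$, then $U+\eta$ solves it with coefficient $\sigma_\lambda((z-\eta)^+)$. The latter is in $\mathscr L$ and is at most $a\rho_{\lambda^{1/4}}$. By Lemma \ref{lem:CFG},
\begin{align*}
\Psi_{\sigma_\lambda}(f,\varphi)+\eta\|\varphi\|\ge\Psi_{a\rho_{\lambda^{1/4}}}(f+\eta,\varphi)\ge\Psi_{a\rho_{\lambda^{1/4}}}(f,\varphi).
\end{align*}
By \eqref{eq:amp}, $\liminf\Psi_{\sigma_\lambda}(f,\varphi)\ge\Psi(f/b,b\varphi)$. Now let $a\to1$ in both bounds and use \eqref{eq:lip}.
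\end{proof}

\section{Moments and total mass}\label{sec:mass}

We first give moment bounds that are linear in the initial condition.

\begin{lemma}\label{lem:mom}
Let $u$ be the solution with coefficient $\rho\in\mathscr S$ and initial condition $f\in\Ct$, where $f\le1$. For $k\ge1$ and $T>0$,
\begin{align}\label{eq:mom}
\E[u(t,x)^k]\le CP_tf(x),\qquad t\le T,\ x\in\R.
\end{align}
For every compact rectangle $K\subset\HH$ and all large $k$,
\begin{align}\label{eq:Holder}
\E\big[\|u\|_{C^{1/8}(K)}^k\big]\le C\int_\R f(x)\e^{-|x|}\,\d x.
\end{align}
The constants do not depend on $\rho$ or $f$.
\end{lemma}

\begin{proof}
Since $z^j\le z+z^k$ for $1\le j\le k$, we may assume $k\ge\max(2,1/\gamma)$. Then $\rho(z)^k\le A^k(z+z^k)$. Put $m(t,x)=\E[u(t,x)^k]$. The Burkholder and Jensen inequalities, together with $p_r^2\le r^{-1/2}p_r$ and $f\le1$, give
\begin{align*}
m(t,\cdot)\le CP_tf+C\int_0^t(t-s)^{-1/2}P_{t-s}m(s,\cdot)\,\d s.
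\end{align*}
Iterate this inequality. The $j$-th term is at most $C^{j+1}t^{j/2}P_tf/\Gamma(1+j/2)$. The remainder tends to zero because $m$ is bounded when $\rho$ is Lipschitz. This proves \eqref{eq:mom}.

Next let $z=(t,x)$ and $z'=(t',x')$ be in $K$, and put
\begin{align*}
D(s,y)=p_{t-s}(x-y)1_{\{s<t\}}-p_{t'-s}(x'-y)1_{\{s<t'\}}.
\end{align*}
Recall that $\iint D^2\le C|z-z'|^{1/2}$. By the Burkholder and Jensen inequalities and \eqref{eq:mom}, the $k$-th moment of $\iint D\rho(u)\,\d\xi$ is at most
\begin{align*}
C|z-z'|^{(k-2)/4}\iint D(s,y)^2P_sf(y)\,\d y\,\d s\le C|z-z'|^{(k-2)/4}\big(P_tf(x)+P_{t'}f(x')\big).
\end{align*}
On $K$, the function $P_tf(x)$ and its first derivatives are bounded by $C\int f\e^{-|x|}\,\d x$. Kolmogorov's continuity theorem now gives \eqref{eq:Holder}.
\end{proof}

The next estimate says that solutions with mass much less than $t^\kappa$ carry almost none of the expected mass. As in the proofs of the compact support property \cite{MP92,Kry97}, the idea is that a nonnegative martingale cannot have large quadratic variation while it stays small.

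\begin{proposition}\label{prop:mass}
If $u_0$ is localized, then in both cases \textup{(A)} and \textup{(B)},
\begin{align*}
\lim_{\eta\downarrow0}\limsup_{\lambda\to\infty}\E\big[\min(\|u(\lambda,\cdot)\|,\eta\lambda^\kappa)\big]=0.
\end{align*}
\end{proposition}

\begin{proof}
Take $\lambda$ so large that $f_\lambda\le1$ and $f_\lambda$ is supported in $[-1,1]$. Put $m=\|f_\lambda\|=\lambda^{-\kappa}\|u_0\|$. Let $U$ be the solution started from $f_\lambda$ with a Lipschitz coefficient $\rho\in\mathscr S$ such that $\rho\ge c\rho_{\lambda^{1/4}}$, and let $M_t=\|U(t,\cdot)\|$. We will bound $m^{-1}\E[M_1\wedge\eta]$ uniformly over such $\rho$. This covers case (B) with $\rho=\sigma_\lambda$. It covers case (A) by taking $\rho=\rho_n$, letting $n\to\infty$ and using Fatou's lemma.

The process $M$ is a continuous martingale with $M_0=m$ and $\d\la M\ra_t=\|\rho(U(t,\cdot))^2\|\,\d t$. Set $q=(1-\gamma)/2$, and note that $q\kappa<\frac12$. It\^o's formula for the concave function $y\mapsto\int_0^y(1-z^q)^+\,\d z$ gives
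\begin{align}\label{eq:Ito}
\E\int_0^1M_t^{q-1}1_{\{0<M_t<1\}}\,\d\la M\ra_t\le2m/q.
\end{align}

For $L\ge1$, let $\Gamma_t$ be the event that at least half of the mass of $U(t,\cdot)$ lies in $\{x:|x|\le L,\ U(t,x)\le L\}$. By \eqref{eq:mom}, for $t\le1$,
\begin{align}\label{eq:bad}
\E[M_t;\Gamma_t^c]\le\frac2L\int_\R\E\big[|x|U(t,x)+U(t,x)^2\big]\,\d x\le\frac{Cm}L.
\end{align}

On $\Gamma_t$, at least a quarter of the mass lies where $M_t/(8L)\le U\le L$. If also $0<M_t<1$, then at those points
\begin{align*}
\rho(U)^2/U\ge c^2\min(\lambda^{1/2}U,U^{2\gamma-1})\ge c_L\min(\lambda^{1/2}M_t,M_t^{1-2q}).
\end{align*}
Here we used $1-2q=\gamma\ge\max(0,2\gamma-1)$. Therefore
\begin{align*}
M_t^{q-1}\frac{\d\la M\ra_t}{\d t}\ge\frac{c_L}4M_t\min(\lambda^{1/2}M_t^q,M_t^{-q}).
\end{align*}
Fix $\delta\in(0,1)$. Since $q\kappa<\frac12$, for large $\lambda$ the minimum is at least $\delta^{-q}$ whenever $m/L\le M_t\le\delta$. Also $\E[M_t;M_t<m/L]\le m/L$. Together with \eqref{eq:Ito} and \eqref{eq:bad}, this gives
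\begin{align*}
\int_0^1\E[M_t;M_t\le\delta]\,\d t\le m\,(C/L+C_L\delta^q).
\end{align*}

Finally, for $t\le1$, Jensen's inequality and Markov's inequality give
\begin{align*}
\E[M_1\wedge\eta]\le\E[M_t\wedge\eta]\le\E[M_t;M_t\le\delta]+\eta m/\delta.
\end{align*}
Integrate over $t$. Then let $\lambda\to\infty$, $\eta\to0$, $\delta\to0$ and $L\to\infty$, in this order.
\end{proof}

\section{The cluster measure}\label{sec:cluster}

We treat the two initial conditions together. Put
\begin{align*}
(m_\lambda,\nu)=\begin{cases}(\lambda^{-\kappa}\|u_0\|,\ \delta_0)&\text{if $u_0$ is localized},\\(\lambda^{-\theta},\ \d x)&\text{if $u_0$ is flat},\end{cases}
\qquad Q_\lambda=m_\lambda^{-1}\P\{u_\lambda\in\cdot\,\}.
\end{align*}
Then $f_\lambda/m_\lambda\to\nu$ vaguely. Throughout, $\lambda$ is large enough that $f_\lambda\le1$.

\begin{proposition}\label{prop:Laplace}
For every $\varphi\in\Phi$,
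\begin{align}\label{eq:liminf}
\liminf_{\lambda\to\infty}Q_\lambda\big[1-\e^{-\la w,\varphi\ra}\big]\ge\la\nu,V\varphi\ra.
\end{align}
If $\varphi\in C_c^+(\HH)$, then the limit exists and equals $\la\nu,V\varphi\ra$.
\end{proposition}

\begin{proof}
Let $\chi\in C_c^+(\R)$ with $\chi\le1$, and let $\eta>0$. Apply \eqref{eq:lower} to $\mu=\chi f_\lambda$ and use Lemma \ref{lem:inv}. This gives
\begin{align*}
\liminf_{\lambda\to\infty}m_\lambda^{-1}\Psi_{\sigma_\lambda}(f_\lambda,\varphi)\ge\int_\R\frac{\Psi(\eta\delta_x,\varphi)}\eta\,\chi(x)\,\nu(\d x).
\end{align*}
Letting $\eta\downarrow0$ and $\chi\uparrow1$ proves \eqref{eq:liminf}.

Now let $\varphi\in C_c^+(\HH)$, and suppose that $u_0$ is localized. Fix $s\in(0,t_\varphi)$ and $\eta\in(0,1)$. For $x\in\R$, let $U$ be the solution with coefficient $\sigma_\lambda$ started from $f=f_\lambda(\cdot-x)$, and put $M=\|U(s,\cdot)\|$. Let $\delta_\lambda$ be the supremum over $\mathcal M_{1/\eta}$ of $|\Psi_{\sigma_\lambda}(\cdot,\varphi^s)-\Psi(\cdot,\varphi^s)|$. Use \eqref{eq:Markov}, and distinguish the events $\{M\le\eta\}$, $\{\eta<M\le1/\eta\}$ and $\{M>1/\eta\}$. Since $\E M=m_\lambda$,
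\begin{align*}
\Psi_{\sigma_\lambda}(f,\varphi)\le\E\big[\Psi(U(s,\cdot),\varphi^s)\big]+\|G\varphi^s\|_\infty\E[M\wedge\eta]+m_\lambda\Big(\frac{\delta_\lambda}\eta+\eta\Big).
\end{align*}
The first term is at most $\la f,P_sV\varphi^s\ra$ by \eqref{eq:upper}. The other terms do not depend on $x$. After division by $m_\lambda$ they vanish as $\lambda\to\infty$ and then $\eta\to0$, by Proposition \ref{prop:mass} (at time $\lambda s$) and Lemma \ref{lem:inv}.

Because $\varphi\in C_c^+(\HH)$, the second bound in \eqref{eq:V} shows that $V\varphi$ is uniformly continuous and that $P_sV\varphi^s\to V\varphi$ uniformly as $s\to0$. Hence
\begin{align}\label{eq:unif}
\Psi_{\sigma_\lambda}(f_\lambda(\cdot-x),\varphi)\le m_\lambda\big(V\varphi(x)+o(1)\big)\quad\text{uniformly in }x.
\end{align}
Taking $x=0$ settles the localized case.

For the flat case, use \eqref{eq:unif} with $u_0(x)=(1-|x|)^+$. The translates $f_\lambda(\cdot-j\lambda^{-1/2})$, $j\in\Z$, have mass $\lambda^{-\kappa}$ and sum to the constant $\lambda^{-\theta}$. By subadditivity,
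\begin{align*}
\lambda^\theta\Psi_{\sigma_\lambda}(\lambda^{-\theta},\varphi)\le\lambda^{-1/2}\sum_{|j|\le L\sqrt\lambda}\big(V\varphi(j\lambda^{-1/2})+o(1)\big)+\int_{|x|\ge L-1}G\varphi(x)\,\d x.
\end{align*}
Let $\lambda\to\infty$ and then $L\to\infty$.
\end{proof}

The next bound does not depend on the size of $\varphi$. It replaces the bound $2/t$ for the log-Laplace equation of super-Brownian motion.

\begin{proposition}\label{prop:finite}
There is a constant $C$ such that $V\varphi\le Ct_\varphi^{-\kappa}$ for all $\varphi\in\Phi$.
\end{proposition}

\begin{proof}
Work in case (A), with a fixed localized $u_0$ of mass one. Choose $\eta>0$ for which the $\limsup$ in Proposition \ref{prop:mass} is at most $\frac12$. We claim that for $0<s<t_\varphi$ and $b=(\eta s^\kappa)^{-1}$,
\begin{align}\label{eq:half}
\|V\varphi^s\|_\infty\le b\quad\text{implies}\quad\|V\varphi\|_\infty\le b/2.
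\end{align}
Indeed, $\Psi(f,\varphi^s)\le\min(1,b\|f\|)$ by \eqref{eq:upper}. By \eqref{eq:liminf} and \eqref{eq:Markov},
\begin{align*}
V\varphi(0)&\le\liminf_{\lambda\to\infty}\lambda^\kappa\,\E\big[\min(1,b\|u_\lambda(s,\cdot)\|)\big]\\
&=b\liminf_{\lambda\to\infty}\E\big[\min(\|u(\lambda s,\cdot)\|,\eta(\lambda s)^\kappa)\big]\le b/2.
\end{align*}
The same holds at every $x$ by translation, which proves \eqref{eq:half}.

Put $b_j=2^jb_0$, $s_j=(\eta b_j)^{-1/\kappa}$ and $r_j=s_1+\dots+s_j$. Choose $b_0$ so that $\sum_{j\ge1}s_j=t_\varphi/2$; thus $b_0=Ct_\varphi^{-\kappa}$. For large $j$,
\begin{align*}
V\varphi^{r_j}\le G\varphi^{r_j}\le\|\varphi\|t_\varphi^{-1/2}\le b_j.
\end{align*}
By \eqref{eq:half}, $V\varphi^{r_j}\le b_j$ implies $V\varphi^{r_{j-1}}\le b_{j-1}$. Descending to $j=0$ gives $V\varphi\le b_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cluster}]
\emph{Step 1: size-biased limits.} Fix $\psi\in C_c^+(\HH)$ and put $X=\la w,\psi\ra$. By \eqref{eq:Holder}, the finite measures $XQ_\lambda$ are tight on $\CC$. By \eqref{eq:mom}, $Q_\lambda[X^2]\le C$. So for $\varphi\in C_c^+(\HH)$ and $s>0$,
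\begin{align*}
\Big|Q_\lambda\big[X\e^{-\la w,\varphi\ra}\big]-s^{-1}Q_\lambda\big[\e^{-\la w,\varphi\ra}-\e^{-\la w,\varphi+s\psi\ra}\big]\Big|\le Cs.
\end{align*}
By Proposition \ref{prop:Laplace}, the Laplace functionals of $XQ_\lambda$ converge. Hence $XQ_\lambda$ converges weakly to a finite measure $Q^\psi$.

Since $y\e^{-y}\le1-\e^{-y}$,
\begin{align*}
Q^\psi\{X=0\}\le Q^\psi[\e^{-nX}]\le n^{-1}\la\nu,V(n\psi)\ra.
\end{align*}
The right side tends to zero as $n\to\infty$, by Proposition \ref{prop:finite}, the bound $V(n\psi)\le nG\psi$ and dominated convergence. So $Q^\psi$ is carried by the open set $\{X>0\}$.

If $\psi\le\psi'$ and $X'=\la w,\psi'\ra$, then $X/X'$ is bounded and continuous on $\{X'>0\}$, and therefore $Q^\psi=(X/X')Q^{\psi'}$. Letting $\psi$ exhaust $\HH$, we obtain a sigma-finite measure $Q$ on $\CC\setminus\{0\}$ with $XQ=Q^\psi$ for every $\psi$.

\emph{Step 2: convergence.} By Step 1, $Q_\lambda[F]\to Q[F]$ whenever $F$ is continuous and $|F|\le CX$ for some $\psi$. Also,
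\begin{align}\label{eq:lsc}
\liminf_{\lambda\to\infty}Q_\lambda[F]\ge Q[F]\quad\text{for lower semicontinuous }F\ge0.
\end{align}
Let $F$ be as in part (1). Then $F(w)=0$ if $\max_Kw\le\eta$, for some rectangle $K$ and some $\eta>0$. Take $\psi\ge1_K$ and write
\begin{align*}
F=F\min(1,nX)+F(1-nX)^+.
\end{align*}
The first term is of the type just treated. The second vanishes unless $\max_Kw>\eta$ and $X<1/n$. These two conditions force $\|w\|_{C^{1/8}(K)}>R_n$, where $R_n\to\infty$. By \eqref{eq:Holder} and \eqref{eq:lsc}, this event has measure at most $C/R_n$ under $Q_\lambda$ and under $Q$. Hence $Q_\lambda[F]\to Q[F]$.

\emph{Step 3: identification.} We have $Q[1-\e^{-\la w,\varphi\ra}]=\la\nu,V\varphi\ra$ for $\varphi\in C_c^+(\HH)$. By differentiation, this determines each $XQ$, and hence $Q$. In the localized case $Q$ therefore depends only on $\gamma$, and we call it $\NN$. Then
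\begin{align*}
\NN_x\big[1-\e^{-\la w,\varphi\ra}\big]=V\varphi(x),\qquad\varphi\in C_c^+(\HH),
\end{align*}
so in the flat case $Q=\NB$. This proves part (1). The scaling property in part (2) follows from part (1), since $(u_\lambda)_{\lambda'}=u_{\lambda\lambda'}$.

By Proposition \ref{prop:finite},
\begin{align}\label{eq:life}
\NN\{w\not\equiv0\text{ on }(t,\infty)\times\R\}\le Ct^{-\kappa}.
\end{align}
Together with \eqref{eq:Holder} and \eqref{eq:lsc}, this gives $\NN[\max_Kw]<\infty$ for compact $K\subset\HH$. So $\NN[w(t,x)]$ is continuous in $(t,x)$. Since $\NN[X]=\lim Q_\lambda[X]=G\psi(0)$ for every $\psi$, it equals $p_t(x)$. This proves part (2).

\emph{Step 4: moments.} Let $\varphi\in\Phi$. Let $g:\R_+\to\mathbb C$ be continuous, of polynomial growth and differentiable at $0$, with $g(0)=0$. We claim that
\begin{align}\label{eq:g}
Q_\lambda\big[g(\la w,\varphi\ra)\big]\to Q\big[g(\la w,\varphi\ra)\big],
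\end{align}
with a finite limit. For linear $g$ this follows from part (2), so we may assume $g'(0)=0$. Then, for some $k$ and every $\delta>0$, $g$ is within $\delta(y+y^k)$ of a continuous function with compact support in $(0,\infty)$. Part (1) applies to that function, and the error is $O(\delta)$ by \eqref{eq:mom} and \eqref{eq:lsc}. This proves \eqref{eq:g}.

Part (3) is the case $g(y)=y^p$, $\varphi=\delta_{(1,0)}$. The limit is positive because $\NB[w(1,0)]=1$.
\end{proof}

\section{Survival and local extinction}\label{sec:ext}

In this section we are in case (A), and $\P_f$ is the law of the solution started from $f\in\Ct$. By \eqref{eq:liminf} and \eqref{eq:g}, $V\varphi(x)\le\NN_x[1-\e^{-\la w,\varphi\ra}]$ for every $\varphi\in\Phi$. Given $B\subset\HH$, let $\varphi$ in \eqref{eq:upper} increase to infinite masses at the points of a countable dense subset of $B$. This gives
\begin{align}\label{eq:hit}
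\P_f\{u\not\equiv0\text{ on }B\}\le\int_\R f(x)\,\NN_x\{w\not\equiv0\text{ on }B\}\,\d x.
\end{align}
The event $\{w\not\equiv0\text{ on }B\}$ is open in $\CC$, so \eqref{eq:lsc} supplies a matching lower bound. It remains to prove that these quantities are finite.

\begin{lemma}\label{lem:KO}
Let $I\subset\R$ be a closed interval, possibly unbounded, and let $d(x)$ be the distance from $x$ to $I$. For $t>0$ and $f\in\Ct$,
\begin{align*}
\P_f\{u\not\equiv0\text{ on }[t,2t]\times I\}\le Ct^{-\kappa}\int_\R f(x)\e^{-c\,d(x)^2/t}\,\d x,
\end{align*}
where $c,C$ depend only on $\gamma$.
\end{lemma}

\begin{proof}
We first show that for $\varphi\in\Phi$ supported in $\{t\}\times I$,
\begin{align}\label{eq:KO}
V\varphi(x)\le Ct^{-\kappa}\e^{-c\,d(x)^2/t}.
\end{align}
By Proposition \ref{prop:finite} we may assume $d(x)\ge\sqrt t$. Put
\begin{align*}
t_k=2^{-k}t,\qquad d_k=2^{-k/4}d(x),\qquad\alpha_k=\sup\{V\varphi^{t-t_k}(y):d(y)\ge d_k\}.
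\end{align*}
By \eqref{eq:V}, $V\varphi^{t-t_k}\le P_{t_{k+1}}V\varphi^{t-t_{k+1}}$. Proposition \ref{prop:finite} and the Gaussian tail bound then give
\begin{align*}
\alpha_k\le\alpha_{k+1}+Ct_k^{-\kappa}\exp\big(-c\,2^{k/2}d(x)^2/t\big).
\end{align*}
Also $\alpha_k\le\|\varphi\|p_{t_k}(d_k)\to0$. Summing over $k\ge0$ proves \eqref{eq:KO}. By \eqref{eq:upper}, the lemma holds with $\{t\}$ in place of $[t,2t]$.

For the full statement we may take $t=1$, by scaling. Let $J=\int f(x)\e^{-c\,d(x)^2}\,\d x$ with $c$ sufficiently small. Put $I_n=\{d\le2^{-n/4}\}$ and $D_n=[1,2]\cap2^{-n}\Z$, and let $A_n$ be the event that $u$ vanishes on $D_n\times I_n$. The fixed-time bound gives $\P_f(A_0^c)\le CJ$.

On $A_n\setminus A_{n+1}$ there is an $s\in D_n$ such that $u(s,\cdot)$ vanishes on $I_n$, while $u(s+2^{-n-1},\cdot)$ does not vanish on $I_{n+1}$. For $y\notin I_n$, the distance from $y$ to $I_{n+1}$ is at least $(1-2^{-1/4})d(y)$. By \eqref{eq:Markov} and the fixed-time bound,
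\begin{align*}
\P_f(A_n\setminus A_{n+1})\le C2^{n\kappa}\sum_{s\in D_n}\int_{I_n^c}P_sf(y)\e^{-c2^nd(y)^2}\,\d y\le C2^{n(\kappa+1)}\e^{-c2^{n/2}}J.
\end{align*}
This is summable in $n$. On $\bigcap_nA_n$, $u$ vanishes on $[1,2]\times I$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ext}]
Lemma \ref{lem:KO} and \eqref{eq:lsc} give
\begin{align}\label{eq:KON}
\NN_x\{w\not\equiv0\text{ on }[t,2t]\times I\}\le Ct^{-\kappa}\e^{-c\,d(x)^2/t}.
\end{align}
Hence $c_1$ and $c_3$ are finite. Summing \eqref{eq:KON} over $t=2^j$, $j\in\Z$, gives
\begin{align*}
\NN\{w\not\equiv0\text{ on }(0,\infty)\times\{|x|\ge R\}\}\le CR^{-2\kappa}.
\end{align*}
So $c_2$ is finite and, in view of \eqref{eq:life}, $\NN$-a.e.\ $w$ has bounded support. The three constants are positive because $\NN[w(t,x)]=p_t(x)$.

Let $u_0$ be localized, and let $O=\{w(1,\cdot)\not\equiv0\}$. By \eqref{eq:hit}, $Q_\lambda(O)\le c_1$. So $Q_\lambda(O)\to c_1$ by \eqref{eq:lsc}, which is the asymptotic formula for the survival probability. For open $O'\subset\CC$, \eqref{eq:lsc} also gives $\liminf Q_\lambda(O'\cap O)\ge\NN(O'\cap O)$. The portmanteau theorem now yields the conditional limit.

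Next take $B=(0,\infty)\times(1,\infty)$. By self-similarity,
\begin{align*}
\NN_x\{w\not\equiv0\text{ on }B\}=c_2(1-x)^{-2\kappa},\qquad x<1.
\end{align*}
So \eqref{eq:hit} and \eqref{eq:lsc} give $Q_\lambda\{w\not\equiv0\text{ on }B\}\to c_2$. Setting $\lambda=R^2$ completes the proof of part (1).

Let $u_0$ be flat. Taking $B=\{(1,0)\}$, we obtain in the same way that $Q_\lambda\{w(1,0)>0\}$ is at most $c_3$ and converges to $c_3$. For $p\in(0,1)$, the values $w(1,0)\le\eta$ therefore contribute at most $c_3\eta^p$ to $Q_\lambda[w(1,0)^p]$ and to $\NB[w(1,0)^p]$. So \eqref{eq:moments} follows from \eqref{eq:g}.

Finally, let $0<\beta<\kappa$. By Lemma \ref{lem:KO},
\begin{align*}
\P\{u\not\equiv0\text{ on }[t,2t]\times[-(2t)^\beta,(2t)^\beta]\}\le C(t^{\beta-\kappa}+t^{-\theta}).
\end{align*}
This is summable along $t=2^j$, $j\ge1$, and the Borel--Cantelli lemma finishes the proof.
\end{proof}

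\section{Spatial fluctuation}\label{sec:avg}

Let $u_0$ be flat. The field $u$ is stationary in space. It is also associated, meaning that nondecreasing functions of finitely many of its values have nonnegative covariance. For Lipschitz $\sigma\ge0$ this is \cite[Theorem A.4]{CKNP23}. It passes to the limit in case (A), as observed in \cite{MuP25}. We use Newman's inequality \cite{New80}: for associated square-integrable $Y_1,\dots,Y_n$ and $\alpha\in\R$,
\begin{align}\label{eq:Newman}
\Big|\E\big[\e^{\ii\alpha\sum_jY_j}\big]-\prod_j\E\big[\e^{\ii\alpha Y_j}\big]\Big|\le C\alpha^2\sum_{j<k}\Cov(Y_j,Y_k).
\end{align}

\begin{proof}[Proof of Theorem \ref{th:avg}]
Take $\lambda=t$ and write
\begin{align*}
U(x)=u_t(1,x),\qquad\varepsilon=t^{-\theta},\qquad\ell=Nt^{-1/2},\qquad r_t=\varepsilon\ell=Nt^{-\kappa}.
\end{align*}
Then $t^{-\kappa}S_{N,t}=\int_0^\ell U(x)\,\d x$, and this has mean $r_t$. By It\^o's isometry and \eqref{eq:mom},
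\begin{align}\label{eq:cov}
\Cov(U(x),U(0))&=\int_0^1\E\big[\sigma_t(u_t(s,0))^2\big]p_{2(1-s)}(x)\,\d s\nonumber\\
&\le\e^{-x^2/4}\Var(U(0))\le C\varepsilon\e^{-x^2/4}.
\end{align}

Fix $L\ge1$ and $z\ge0$. Put $n=\lfloor\ell/L\rfloor$ and
\begin{align*}
Y_j^z=\int_{(j-1)L}^{jL}(U(x)-z)^+\,\d x,\qquad X_L^z(w)=\int_0^L(w(1,x)-z)^+\,\d x.
\end{align*}
The variables $Y_j^z$ are associated and identically distributed. Both $(y-z)^+$ and $y-(y-z)^+$ are nondecreasing in $y$, so association and \eqref{eq:cov} give
\begin{align}\label{eq:blocks}
\sum_{j<k\le n}\Cov(Y_j^z,Y_k^z)\le\sum_{j<k\le n}\Cov(Y_j^0,Y_k^0)\le Cn\varepsilon\le Cr_t/L.
\end{align}
The integral of $U$ over $[nL,\ell]$ has mean at most $\varepsilon L$, which tends to zero. So it can be ignored in the limits of integrals below.

\emph{Part (1).} By \eqref{eq:g}, $\Var(Y_1^0)\sim\varepsilon\,\NB[(X_L^0)^2]$ and $\E[(Y_1^0)^3]\le C_L\varepsilon$. If the $Y_j^0$ were independent, Lyapunov's theorem would show that $r_t^{-1/2}\sum_{j\le n}(Y_j^0-\E Y_j^0)$ is asymptotically normal with variance
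\begin{align*}
v_L=L^{-1}\NB[(X_L^0)^2]=\NN\Big[\iint w(1,x)w(1,y)\Big(1-\frac{|x-y|}L\Big)^+\d x\,\d y\Big].
\end{align*}
By \eqref{eq:Newman} and \eqref{eq:blocks}, the dependence changes the characteristic function at $\alpha$ by at most $C\alpha^2/L$. As $L\to\infty$, $v_L$ increases to $v>0$, and $v_L\le C$ by \eqref{eq:cov}. This proves part (1).

\emph{Part (2).} By \eqref{eq:g} if $z=0$, and by Theorem \ref{th:cluster}(1) if $z>0$,
\begin{align*}
\prod_{j\le n}\E\big[\e^{\ii\alpha Y_j^z}\big]=\big(1+\varepsilon Q_t[\e^{\ii\alpha X_L^z}-1]\big)^n\to\exp\Big(\frac rL\,\NB\big[\e^{\ii\alpha X_L^z}-1\big]\Big).
\end{align*}
If $w$ has bounded support, then as $L\to\infty$,
\begin{align*}
\frac1L\int_\R\big(\e^{\ii\alpha X_L^z(w(\cdot,\cdot-x))}-1\big)\,\d x\to\e^{\ii\alpha\|(w(1,\cdot)-z)^+\|}-1.
\end{align*}
The left side is bounded in modulus by $|\alpha|\,\|w(1,\cdot)\|$, which is $\NN$-integrable. By \eqref{eq:Newman}, \eqref{eq:blocks} and dominated convergence,
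\begin{align}\label{eq:Poisson}
\int_0^\ell(U(x)-z)^+\,\d x\xrightarrow{\rm d}\sum_i\|(w_i(1,\cdot)-z)^+\|.
\end{align}
The case $z=0$ is the assertion about $S_{N,t}$.

Let $h(z)=\NN\{\max_xw(1,x)>z\}$, so that $h(0)=c_1$. The left side of \eqref{eq:Poisson} vanishes exactly when $\max_{[0,\ell]}U\le z$. Hence
\begin{align*}
\limsup_{t\to\infty}\P\Big\{\max_{[0,\ell]}U\le z\Big\}\le\e^{-rh(z)}.
\end{align*}
In the other direction, association gives
\begin{align*}
\P\Big\{\max_{[0,\ell]}U\le z\Big\}\ge\Big(1-\varepsilon Q_t\Big\{\max_{[0,L]}w(1,\cdot)>z\Big\}\Big)^{n+1}.
\end{align*}
For $0<z'<z$, Theorem \ref{th:cluster}(1) and \eqref{eq:KON} give
\begin{align*}
\limsup_{t\to\infty}Q_t\Big\{\max_{[0,L]}w(1,\cdot)>z\Big\}\le\NB\Big\{\max_{[0,L]}w(1,\cdot)>z'\Big\}\le Lh(z')+C.
\end{align*}
In case (A), the same bound holds for $z'=z=0$, by \eqref{eq:hit}. Let $L\to\infty$ and $z'\uparrow z$. We conclude that $\P\{\max_{[0,\ell]}U\le z\}\to\e^{-rh(z)}$ at every continuity point $z>0$ of $h$, and in case (A) also at $z=0$. This proves part (2).

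\emph{Part (3).} Fix $\eta>0$. By \eqref{eq:Holder} and stationarity,
\begin{align*}
\P\Big\{\max_{[0,\ell]}U>\eta\Big\}\le C_\eta\,\varepsilon(1+\ell)\to0.
\end{align*}
Outside this event, $S_{N,t}/N=(\varepsilon\ell)^{-1}\int_0^\ell\min(U(x),\eta)\,\d x$. By \eqref{eq:g}, the mean of the latter variable converges to $\NB[\min(w(1,0),\eta)]$. This tends to zero as $\eta\to0$, by dominated convergence, and part (3) follows.
\end{proof}

\appendix
\section{}

The following argument is that of Cox, Fleischmann and Greven \cite{CFG96}. It is included because we need the inequality \eqref{eq:concave} as well as the comparison of coefficients.

\begin{proof}[Proof of Lemma \ref{lem:CFG}]
Let $\mathcal K$ be the set of continuous nonincreasing functions $H:\R_+^d\to[0,1]$ such that
\begin{align*}
H(f+g+h)-H(f+h)\ge H(f+g)-H(f),\qquad f,g,h\in\R_+^d.
\end{align*}
By telescoping, it is enough to require this for $g$ and $h$ along coordinate axes. The set $\mathcal K$ contains $y\mapsto\e^{-a\cdot y}$ for $a\in\R_+^d$. It is closed under products, under composition with matrices having nonnegative entries, and under continuous pointwise limits.

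It is also preserved by running the diffusion $\d X=\rho(X)\,\d B$, $\rho\in\mathscr L$, in one coordinate. Indeed, $X_t$ is nondecreasing in $X_0$, which preserves monotonicity and the sign of the mixed differences. Convexity in the chosen coordinate is preserved because, for bounded convex $k$, the expectation $\E[k(X_t)]$ is convex in $X_0$. This expectation is also nondecreasing in $\rho$. For these two facts see \cite{Haj85,Hob98}.

Now consider the finite-difference system
\begin{align*}
\d X_j=\frac{n^2}2(X_{j+1}-2X_j+X_{j-1})\,\d t+\sqrt n\,\rho(X_j)\,\d B_j,\qquad|j|\le n^2,
\end{align*}
with independent Brownian motions $B_j$, zero boundary values, and $X_j(0)=f(j/n)$. The linear part generates matrices with nonnegative entries. By Trotter's product formula, the semigroup of the system preserves $\mathcal K$, and its action on $\mathcal K$ is nondecreasing in $\rho$. Use the Markov property and closure under products. It follows that for $a_i\ge0$,
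\begin{align*}
\E\Big[\exp\Big(-\sum_ia_iX_{j_i}(t_i)\Big)\Big]
\end{align*}
belongs to $\mathcal K$ as a function of $X(0)$, and is nondecreasing in $\rho$.

For $\rho\in\mathscr L$ and $f\in C_c^+(\R)$, the field $X_{\lfloor nx\rfloor}(t)$ converges to $u(t,x)$ in finite-dimensional distributions as $n\to\infty$. This is the standard lattice approximation; see \cite{Fun83,JKM17,CK20}. The lemma follows for compactly supported initial conditions and finitely supported $\varphi$. General $\varphi\in\Phi$ are handled by the continuity of $u$. General initial conditions are handled by truncation, since the solutions $u^f$ and $u^g$ started from $f\ge g$ satisfy $\E|u^f(t,x)-u^g(t,x)|=P_t(f-g)(x)$.
\end{proof}

\end{document}
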